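\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}

\DeclareMathOperator{\DISC}{DISC}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\spn}{span}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Ad}{\mathbb A}
\newcommand{\MM}{\mathfrak M}
\newcommand{\NN}{\mathfrak N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ce}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Quadratic equations of rank five in dense sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Roth's theorem has an analogue for diagonal quadratic equations in five variables. For quadratic forms that are far from diagonal, the known methods for counting solutions in a prescribed set require at least eight variables.

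We prove a counting lemma for every non-diagonal quadratic form of rank at least five. It says that the number of solutions, counted with an arbitrary bounded weight on each variable, is determined by the distribution of the weights in arithmetic progressions. The bound on the rank is best possible. It follows that an indefinite form of rank at least five has a zero with distinct coordinates in every set of positive upper density if and only if its coefficients sum to zero. The proof has parallels with the doubling and densification method that Conlon, Fox and Zhao introduced for sparse pseudorandom graphs.
\end{abstract}

\tableofcontents

\section{Introduction}

Roth's theorem \cite{Roth} says that every set of integers of positive upper density contains a non-trivial solution of $x+y=2z$. Its proof rests on a counting statement: a set that is suitably well distributed contains about as many solutions as a random set of the same density.

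Such statements are harder to prove for quadratic equations, whose solutions are much sparser. When the equation is diagonal, the associated exponential sum factors and restriction estimates apply to each factor. For a general form there is no factorization. The problem has been to count solutions in arbitrary dense sets with no more variables than the five that the circle method needs to count them in $\ZZ$.

We solve this problem by regarding the set of all integer solutions as a sparse pseudorandom host. Conlon, Fox and Zhao \cite{CFZ} showed how to count inside a sparse pseudorandom graph using two reductions, doubling and densification. Our argument has loose analogues of both for the integer points on a quadric.

\subsection{Quadratic equations in dense sets}

Let $Q$ be a quadratic form in $k$ variables with integer coefficients. We call $Q$ \emph{density regular} if every set of positive integers of positive upper density contains distinct $x_1,\dots,x_k$ with $Q(x)=0$. The integers congruent to $1$ modulo a large prime show that this forces $Q(\one)=0$, where $\one=(1,\dots,1)$. Browning and Prendiville \cite{BP} proved the following converse.

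\begin{thm}
If $k\ge5$ and $c_1,\dots,c_k$ are non-zero integers with sum zero, then $c_1x_1^2+\dots+c_kx_k^2$ is density regular.
\end{thm}

Partition regularity for diagonal forms in five or more variables was then characterized by Chow, Lindqvist and Prendiville \cite{CLP}. Restriction estimates also handle some equations that are close to diagonal, as in Keil's work \cite{K1} on a diagonal quadric and a hyperplane in seven variables.

More variables have been needed for other forms. Keil \cite{K2} studied translation-invariant forms in dense sets, and Zhao \cite{Z2} treated them in nine variables. Pei, Tan, Zhang and Zhao \cite{PTZZ} recently handled generic translation-invariant forms in eight variables, working in dense subsets of the primes. The parallel problem for prime variables was solved by Liu \cite{Liu} for a wide class of forms in ten variables, by Zhao \cite{Z1} in nine, and by Green \cite{Green} for generic forms in eight (see also \cite{Kow}).

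Our first theorem needs only rank five. It assumes neither genericity nor translation invariance. We write $[N]=\{1,\dots,N\}$.

\begin{theorem}\label{thm:roth}
Let $Q$ be an indefinite non-diagonal quadratic form in $k$ variables, of rank at least five, with $Q(\one)=0$. For every $\delta>0$ there is $c>0$ such that the following holds for all large $N$. If $A\subseteq[N]$ and $|A|\ge\delta N$, then $Q$ has at least $cN^{k-2}$ zeros in $A^k$ with distinct coordinates.
\end{theorem}

The total number of zeros in $[N]^k$ has order $N^{k-2}$. Theorem~\ref{thm:roth} is false for forms of rank four, as we show in Section~\ref{sec:sharp}. Combining it with the theorem of Browning and Prendiville gives a classification.

\begin{corollary}
An indefinite quadratic form of rank at least five is density regular if and only if its coefficients sum to zero.
\end{corollary}

If the quadric contains a suitable rational plane through $\one$, the existence of solutions, though not their number, follows from Szemer\'edi's theorem (see \cite{BP}). Many quadrics contain no plane. One example is $x_1^2+x_2^2+x_3^2=3x_4x_5$.

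\subsection{A counting lemma}

Theorem~\ref{thm:roth} comes from a counting lemma with a weak hypothesis.

\begin{definition}[DISC]
A function $f\colon\ZZ\cap[-N,N]\to[-1,1]$ satisfies $\DISC(\epsilon)$ if $|\sum_{x\in P}f(x)|\le\epsilon N$ for every arithmetic progression $P$ in its domain.
\end{definition}

\begin{theorem}[Counting lemma]\label{thm:count}
Let $Q$ be a non-diagonal quadratic form in $k$ variables, of rank at least five. For every $\theta>0$ there is $\epsilon>0$ such that the following holds for all large $N$ and all integers $n$. If $f_1,\dots,f_k\colon\ZZ\cap[-N,N]\to[-1,1]$ and at least one $f_i$ satisfies $\DISC(\epsilon)$, then
\[
\Bigl|\sum_{Q(x)=n}f_1(x_1)\cdots f_k(x_k)\Bigr|\le\theta N^{k-2}.
\]
\end{theorem}

Diagonal forms must be excluded. With $e(t)=e^{2\pi it}$, each function $e(\sqrt2\,c_ix^2)$ has small discrepancy, but $\prod_ie(\sqrt2\,c_ix_i^2)$ is constant on the solutions of $\sum c_ix_i^2=n$.

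By telescoping, Theorem~\ref{thm:count} gives an asymptotic formula for well-distributed sets. Suppose that $A_i\subseteq[N]$ and that $1_{A_i}-\alpha_i1_{[N]}$ satisfies $\DISC(o(1))$ for each $i$. Then the number of solutions in $A_1\times\dots\times A_k$ is $\alpha_1\cdots\alpha_k$ times the number in $[N]^k$, with error $o(N^{k-2})$. This applies, for any fixed $\eta>0$, to the integers with no prime factor above $N^\eta$.

Unlike much of the earlier work, our proofs give no explicit bounds, and they do not apply to the primes.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:strategy} outlines the argument. Section~\ref{sec:host} establishes the properties of the unweighted solution set that we need, including densification. In Section~\ref{sec:weights} we introduce doubling and prove Theorem~\ref{thm:count}. We deduce Theorem~\ref{thm:roth} in Section~\ref{sec:app} and discuss the limits of the results in Section~\ref{sec:conclude}.

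\section{Counting strategy}\label{sec:strategy}

Let $\Gamma$ be the set of solutions of $Q(x)=n$. We want to show that the coordinates of a random point of $\Gamma$ are nearly independent, once we know their approximate sizes and their residues to small moduli. We use two reductions, both named after analogous steps in \cite{CFZ}.

\emph{Densification.} In \cite{CFZ}, a path of two sparse edges is replaced by one dense weighted edge. Here we sum over three variables that carry no weight. The resulting weight on the other variables is dense, and it depends essentially only on their sizes and residues. When $k=5$, this lets us count with two weights.

\emph{Doubling.} To reduce the number of weights, fix $x_3,\dots,x_k$ and apply the Cauchy--Schwarz inequality. This doubles $(x_1,x_2)$ and discards $f_3,\dots,f_k$, leaving four weights. We do not double over the whole conic on which $(x_1,x_2)$ lies, since that would produce a system of two equations. We use only pairs $(x,\rho x)$, where $\rho$ is a rational rotation of the conic of bounded height. For each $\rho$ we obtain
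\[
\sum_{x\in\Gamma}f_1(x_1)\,f_2(x_2)\,f_1((\rho x)_1)\,f_2((\rho x)_2),
\]
which counts four linear forms in the original host. If these forms are independent, there is a plane on which three of them vanish, because $k\ge5$. Doubling along that plane leaves two weights, and densification takes over.

Two points need care. First, a typical solution must have many integral images $\rho x$. These are supplied by small primes modulo which the conic degenerates. Second, the four forms may satisfy a linear relation. In that case we use a further family of rotations to move the copies of $(x_1,x_2)$ into general position with respect to one another.

Moving integer points on a quadric by rational rotations goes back to Linnik \cite{Lin}. The use of small prime factors together with the Cauchy--Schwarz inequality is the idea behind the Daboussi--K\'atai criterion \cite{Kat}, which Frantzikinakis and Host \cite{FH} applied to quadratic forms. Our formulation in terms of conditional expectations follows Furstenberg's notion of relative weak mixing \cite{Fur}.

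\section{Counting in $\Gamma$}\label{sec:host}

\subsection{Notation}

Our theorems are proved by compactness, so we work in an ultraproduct with Loeb measure (see \cite{Cut}). Thus $N$ is an infinite integer, while forms, linear maps and implied constants are standard. We identify a bounded internal function with its standard part.

Let $E\cong\QQ^d$ be a rational vector space. A \emph{box} in $E$ is a set
\[
\{x\in m^{-1}\,{}^*\ZZ^d:\ |x|\le mN\},
\]
where $m$ is a standard positive integer. The union $\Omega(E)$ of the boxes does not depend on the basis. Let $\lambda$ be the $\sigma$-finite Loeb measure on $\Omega(E)$ obtained by giving each point mass $N^{-d}$.

Let $\Ad$ be the ring of adeles of $\QQ$. A point $x\in\Omega(E)$ has \emph{local coordinates} $\loc(x)\in E\otimes\Ad$, consisting of the real standard part of $x/N$ and the $p$-adic standard parts of $x$. The image of $\lambda$ under $\loc$ is Haar measure. A function is \emph{local} if it is a measurable function of $\loc(x)$, and we also regard it as a function on $E\otimes\Ad$.

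For a bounded measurable $f$ on $\Omega(E)$, let $\bar f$ be its conditional expectation given $\loc$. If $f$ satisfies $\DISC(\epsilon)$ with $\epsilon$ infinitesimal and is extended by zero to $\Omega(\QQ)$, then $\bar f=0$. Fubini's theorem for Loeb measure gives
\begin{equation}\label{eq:fubini}
\overline{f\otimes g}=\bar f\otimes\bar g
\qquad\text{and}\qquad
\overline{f\circ\pi}=\bar f\circ\pi
\end{equation}
for every linear surjection $\pi$. We also use the fact that a bounded measurable function on a box agrees almost everywhere with a bounded internal one.

\begin{setup}\label{setup}
Let $Q$ be an integral quadratic form of rank at least five on $V=\QQ^k$, and let $B$ be the symmetric bilinear form with $Q(x)=B(x,x)$. Let $n=O(N^2)$ be an integer and put
\[
\Gamma=\{x\in\Omega(V):Q(x)=n\}.
\]Let $\mu$ be the Loeb measure on $\Gamma$ obtained by giving each point mass $N^{2-k}$. For a bounded measurable $F$ on $\Gamma$, let $\ce F$ be its conditional expectation given $\loc$.
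\end{setup}

Every rational isometry $\rho$ of $Q$ permutes $\Gamma$, preserves $\mu$ and commutes with $\loc$. Hence
\begin{equation}\label{eq:equivariant}
\ce{F\circ\rho}=\ce F\circ\rho .
\end{equation}

Let $n_\infty$ be the standard part of $n/N^2$, and let $n_p\in\ZZ_p$ be the $p$-adic standard part of $n$. For each place $v$, let $\sigma_v$ be the measure $|dx/dQ|$ on the non-singular points of $\{Q=n_v\}\subseteq\QQ_v^k$. The next lemma is the classical Hardy--Littlewood formula for solutions in a fixed region and a fixed residue class, which holds uniformly in $n$ \cite{Birch,Sch}.

\begin{lemma}\label{lem:HL}
Assume Setup~\ref{setup}. The product $\prod_p\sigma_p(\ZZ_p^k)$ converges absolutely, and the image of $\mu$ under $\loc$ is the Radon measure $\sigma=\prod_v\sigma_v$.
\end{lemma}

Note that each $\sigma_v$ gives measure zero to every hyperplane.

\subsection{A mean value estimate}

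For $P\ge1$, let
\[
\MM(P)=\{\alpha\in[0,1]:\|q\alpha\|\le P/N^2\text{ for some }1\le q\le P\}.
\]
This set has measure at most $2P^2/N^2$, and it is all of $[0,1]$ when $P\ge N$. We use the standard bound \cite{B93}
\begin{equation}\label{eq:gauss}
\sum_uw(u/N)e(\alpha u^2+\xi u)\ll_w N\bigl(q+N^2|q\alpha-a|\bigr)^{-1/2},
\end{equation}
valid for smooth compactly supported $w$, uniformly in $\xi$, whenever $(a,q)=1$, $q\le N$ and $|q\alpha-a|\le1/N$. The proof of the next lemma follows Bourgain's treatment of the squares \cite{B89}.

\begin{lemma}\label{lem:mean}
Let $R$ be an integral quadratic form in $m$ variables, of rank at least two. Let $T(\alpha)=\sum_y\Psi(y)e(\alpha R(y))$, where $|\Psi|\le1$ and $y$ runs over the integer points with $|y|\le CN$. Then, for every $\eta>0$ and $P\ge1$,
\[
\int_{\MM(P)}|T|^2\ll_{R,C,\eta}P^\eta N^{2m-2}.
\]
\end{lemma}

\begin{proof}
Diagonalize $R$ over $\QQ$ and rescale $\alpha$. This changes $C$ and $P$ only by constant factors. After fixing all but two variables and applying Minkowski's inequality, we may assume that $m=2$ and $R=c_1y_1^2+c_2y_2^2$ with $c_1c_2\ne0$. If $P>N^{1/10}$, the result follows from Parseval's identity and the divisor bound.

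Otherwise, cover $\MM(P)$ by $O(\log2P)$ sets of the form
\[
\NN=\{a/q+\beta \bmod 1:\ D\le q<2D,\ (a,q)=1,\ |\beta|\le P/N^2\},
\]
with $D\le P$. Put
\[
I=\int_\NN|T|^2=\sum_y\Psi(y)\int_\NN\overline{T(\alpha)}\,e(\alpha R(y))\,d\alpha .
\]
Let $S(\alpha)=\sum_yw(y_1/N)w(y_2/N)e(\alpha R(y))$, where $w$ is a smooth majorant of $1_{[-C,C]}$. The Cauchy--Schwarz inequality in $y$ gives
\[
I^2\ll N^2\iint_{\NN^2}|T(\alpha)T(\alpha')S(\alpha-\alpha')|\,d\alpha\,d\alpha'
\le N^2I\,\sup_{\alpha\in\NN}\int_\NN|S(\alpha-\alpha')|\,d\alpha'.
\]
If $q''$ is the denominator of $a/q-a'/q'$, then \eqref{eq:gauss} gives
\[
S(\alpha-\alpha')\ll\frac{N^2}{q''(1+N^2|\beta-\beta'|)}.
\]
Hence the last integral is $O(\log(2P)\sum_{a'/q'}1/q'')$.

Write $g=(q,q')$. Then $q''=qq'/(gd)$, where $d$ is the greatest common divisor of $g$ and $aq'/g-a'q/g$. Since $d$ is coprime to $q/g$, there are at most $q'/d$ values of $a'$ for given $q'$ and $d$. Writing $\tau$ for the divisor function, we obtain
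\[
\sum_{a'/q'}\frac1{q''}\le\frac{\tau(q)}q\sum_{q'<2D}(q,q')\le2\tau(q)^2 .
\]
The divisor bound completes the proof.
\end{proof}

\subsection{Densification}

\begin{lemma}[Densification]\label{lem:dense}
Assume Setup~\ref{setup}. Let $\pi\colon V\to E$ be a linear surjection such that the restriction of $Q$ to $\ker\pi$ has rank at least three. Then the image of $\mu$ under $\pi$ is absolutely continuous with respect to $\lambda$, and
\[
\ce{\Psi\circ\pi}=\bar\Psi\circ\pi
\]
for every bounded measurable $\Psi$ on $\Omega(E)$.
\end{lemma}

\begin{proof}
Choose a non-degenerate three-dimensional subspace $K\subseteq\ker\pi$, and write $x=u+y$ with $u\in K$ and $y\in K^\perp$. By \eqref{eq:fubini}, we may assume that $\pi(x)=y$. Note that $Q$ has rank at least two on $K^\perp$.

It suffices to work in one box. Choose coordinates on $K$ and $K^\perp$ in which this box consists of integer points and $Q|_K$ is diagonal. Multiplying the equation by a constant, we may assume that its coefficients are integers. Let $\phi(u)$ be a product of smooth compactly supported functions of the $u_i/N$, multiplied by the indicator of a residue class to a standard modulus. For an internal $\Psi$ with $|\Psi|\le1$, supported on the integer points with $|y|\le CN$,
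\[
\sum_{Q(u)+Q(y)=n}\phi(u)\Psi(y)=\int_0^1S(\alpha)T(\alpha)e(-\alpha n)\,d\alpha,
\]
where $S(\alpha)=\sum_u\phi(u)e(\alpha Q(u))$ and $T(\alpha)=\sum_y\Psi(y)e(\alpha Q(y))$.

By \eqref{eq:gauss} and Dirichlet's approximation theorem, $S\ll N^3P^{-3/2}$ outside $\MM(P)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:mean}, the contribution of $\MM(2P)\setminus\MM(P)$ is
\[
\ll N^3P^{-3/2}\cdot\frac PN\cdot P^{1/6}N^{k-4}=P^{-1/3}N^{k-2}.
\]
Summing over dyadic $P\ge P_0$, where $P_0$ is standard, we obtain
\[
\int\phi(u)\Psi(y)\,d\mu=\int\Psi\kappa\,d\lambda+O_\phi(P_0^{-1/3}),
\qquad
\kappa(y)=\frac1N\int_{\MM(P_0)}S(\alpha)e\bigl(\alpha(Q(y)-n)\bigr)\,d\alpha .
\]
The function $\kappa$ is bounded. On each residue class modulo $P_0!$ it is a Lipschitz function of $y/N$, so it is local.

The error is uniform in $\Psi$. Thus the image of $\phi\,\mu$ under $\pi$ is a limit, in total variation, of measures with local densities, and so it has a local density itself. This gives absolute continuity. It also shows that $(\Psi-\bar\Psi)\circ\pi$ is orthogonal to every product of $\phi(u)$ with a bounded local function of $y$ supported in the box. Such products span a dense set of local functions, and the result follows.
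\end{proof}

The rank of $Q$ drops by at most two on a hyperplane, so Lemma~\ref{lem:dense} applies to every non-zero linear form $\pi$.

\subsection{Rotations}

For the rest of this section, $Q$ is non-singular. A vector $v$ is \emph{isotropic} if $Q(v)=0$. We call a rational plane $\Pi\subseteq V$ \emph{admissible} if $Q$ does not vanish identically on it.

Given a basis $a,b$ of an admissible plane $\Pi$, put
\[
Jx=B(x,a)b-B(x,b)a,\qquad\Delta=B(a,b)^2-Q(a)Q(b).
\]
Then $J$ is skew-adjoint, it has kernel $\Pi^\perp$ and image $\Pi$, and $J^3=\Delta J$. The \emph{rotations of $\Pi$} are the isometries
\begin{equation}\label{eq:cayley}
\rho_t=(1+tJ)(1-tJ)^{-1}=1+\frac{2t}{1-\Delta t^2}\,(J+tJ^2),
\end{equation}
where $t\in\QQ$ and $\Delta t^2\ne1$. We also allow $t=\infty$ if $\Delta\ne0$. The rotations form an abelian group $G_\Pi$. It is $\mathrm{SO}(\Pi)$ if $\Delta\ne0$, and it is isomorphic to $(\QQ,+)$ if $\Delta=0$. Two properties can be read off from \eqref{eq:cayley}.
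\begin{itemize}
\item[(R1)] If $\rho\ne1$, then $\rho-1$ has kernel $\Pi^\perp$ and image $\Pi$.
\item[(R2)] If $\rho v-v$ lies in a subspace $Z$ for two distinct rotations $\rho\ne1$, then $Jv,J^2v\in Z$.
\end{itemize}

The group $G_\Pi$ preserves $\sigma$. This measure is infinite, so Poincar\'e recurrence is not automatic.

\begin{lemma}[Recurrence]\label{lem:rec}
Assume Setup~\ref{setup}, with $Q$ non-singular. Let $\Pi$ be admissible and let $Y\subseteq V\otimes\Ad$ be measurable. Then for $\sigma$-almost every $\omega\in Y$ there are infinitely many $\rho\in G_\Pi$ with $\rho\omega\in Y$.
\end{lemma}

\begin{proof}
We claim that for almost every $\omega$ there is a compact set $C$ such that $\rho\omega\in C$ for infinitely many $\rho$. To see that this suffices, let $Y_D$ be the set of $\omega\in Y$ with at most $D$ returns to $Y$. For every $\omega$, at most $D$ rotations send $\omega$ into $Y_D$. Hence, for compact $C$,
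\[
\int_{Y_D}\#\{\rho:\rho\omega\in C\}\,d\sigma
=\int_C\#\{\rho:\rho^{-1}\omega\in Y_D\}\,d\sigma\le D\sigma(C)<\infty .
\]
Letting $C$ run through a countable exhaustion, the claim gives $\sigma(Y_D)=0$.

To prove the claim, fix a large finite set $\Sigma$ of places and restrict to those $\omega$ that are integral outside $\Sigma$. After normalization, the components $\omega_p$ with $p\notin\Sigma$ are independent random variables. If $\ell,\ell'$ are linear forms over $\ZZ_p$ that are independent modulo $p$, then
\begin{equation}\label{eq:modp}
\Pr\bigl(p\mid\ell(\omega_p),\ p\nmid\ell'(\omega_p)\bigr)=1/p+O(1/p^2).
\end{equation}
Indeed, by Hensel's lemma, each non-zero solution modulo $p$ has $\sigma_p$-measure $p^{1-k}$, while the zero class has measure $O(p^{2-k})$. There are $p^{k-1}(1+O(1/p))$ solutions modulo $p$. Of these, $p^{k-2}(1+O(1/p))$ lie in $\ker\ell$, where $Q$ has rank at least three. At most $2p^{k-3}$ lie in $\ker\ell\cap\ker\ell'$, where $Q$ is non-zero.

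\emph{Case 1: $\Delta$ is zero or is not a rational square.} Let $\mathbf G$ be the algebraic group whose rational points are $G_\Pi$. It is the additive group or the norm-one torus of a quadratic field, so $\mathbf G(\Ad)=C_0\,G_\Pi$ for some compact set $C_0$ \cite[Chapter 5]{PR}. We show that almost surely there are infinitely many primes $p$ with an element
\[
g_p\in\mathbf G(\QQ_p)\setminus\mathbf G(\ZZ_p)
\quad\text{such that $g_p\omega_p$ is integral.}
\]

Suppose that $\Delta\ne0$ and that $\Delta$ is a square modulo $p$. Then $\Pi$ has an isotropic basis over $\ZZ_p$, and $\mathbf G(\QQ_p)$ acts on the corresponding coordinates by $(x',x'')\mapsto(rx',x''/r)$. If $p\mid x'$, take $r=1/p$.

If $\Delta=0$, choose the basis with $Q(a)\ne0$ and $Q(b)=B(a,b)=0$. Put $\xi=B(\omega_p,a)$ and $\zeta=B(\omega_p,b)$, so that
\[
\rho_t\omega_p=\omega_p+2t(\xi b-\zeta a)-2t^2\zeta Q(a)b .
\]
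Almost surely $\zeta\ne0$. If $p\mid\zeta$ and $p\nmid\xi$, take $t=\xi/(\zeta Q(a))$. Then $t\notin\ZZ_p$, while $\rho_t\omega_p=\omega_p-2\xi a/Q(a)$ is integral.

In either situation, \eqref{eq:modp}, Dirichlet's theorem on primes and the Borel--Cantelli lemma give infinitely many such $p$. Regard $g_p$ as an element of $\mathbf G(\Ad)$. The points $g_p\omega$ lie in one compact set, while the elements $g_p$ leave every compact set. Writing each $g_p$ as an element of $C_0$ times an element of $G_\Pi$ proves the claim.

\emph{Case 2: $\Delta$ is a non-zero square.} Now the coordinates $x',x''$ are rational linear forms, and the rotations are $(x',x'')\mapsto(rx',x''/r)$ with $r\in\QQ^\times$. We use a pigeonhole argument of a kind familiar from the study of close divisors (see \cite{MT}).

Call $p\notin\Sigma$ \emph{active} if it divides exactly one of $x'$ and $x''$. By \eqref{eq:modp}, this has probability $2/p+O(1/p^2)$. The two possibilities are equally likely, since interchanging $x'$ and $x''$ is an isometry.

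Let $M$ be the product of the active primes up to $z$. By the inequalities of Chebyshev and Markov, with probability tending to one as $z\to\infty$, the number $M$ has at least $1.9\log\log z$ prime factors and $\log M\le(\log z)^{1.1}$. It then has at least $(\log z)^{1.3}$ divisors, and they lie in $O((\log z)^{1.1})$ dyadic intervals.

Given $M$, the product $d$ of its prime factors that divide $x'$ is a uniformly random divisor of $M$. So, with probability tending to one, there are at least $(\log z)^{0.1}$ divisors $d'$ of $M$ with $1/2\le d'/d\le2$. Each ratio $r=d'/d$ is a unit at the primes in $\Sigma$, and the corresponding rotation keeps $\omega$ integral outside $\Sigma$. These rotations therefore keep $\omega$ in a compact set that does not depend on $z$. Letting $z\to\infty$ proves the claim.
\end{proof}

\section{Counting with weights}\label{sec:weights}

A \emph{weight} is a bounded real measurable function on $\Omega(\QQ)$. This section proves the following form of the counting lemma.

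\begin{proposition}\label{prop:main}
Assume Setup~\ref{setup}, with $Q$ non-diagonal. Then, for all weights $f_1,\dots,f_k$,
\[
\ce{f_1(x_1)\cdots f_k(x_k)}=\bar f_1(x_1)\cdots\bar f_k(x_k).
\]
\end{proposition}

To deduce Theorem~\ref{thm:count}, suppose that it fails for some $\theta$. Take an ultraproduct of counterexamples with $\epsilon\to0$ and $N\to\infty$. Then $n=O(N^2)$ and some $\bar f_i$ vanishes, while $|\int\prod_if_i(x_i)\,d\mu|\ge\theta$. This contradicts Proposition~\ref{prop:main}.

We assume Setup~\ref{setup} throughout this section. Until Section~\ref{sec:finish}, we also assume that $Q$ is non-singular.

\subsection{Doubling}

\begin{lemma}[Doubling]\label{lem:double}
Let $\Pi$ be admissible. Let $F$ and $H$ be bounded real measurable functions on $\Gamma$, with $H$ invariant under $G_\Pi$. Put $c_\rho=\ce{F\cdot(F\circ\rho)}$. If there is a constant $D$ with $\sum_{\rho\in G_\Pi}c_\rho^2\le D$ almost everywhere, then $\ce{FH}=0$.
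\end{lemma}

In particular, the lemma applies if $c_\rho=0$ for all but finitely many $\rho$.

\begin{proof}
We may assume that $|H|\le1$. Put $h=\ce{FH}$. By \eqref{eq:equivariant},
\[
h\circ\rho=\ce{(F\circ\rho)H}
\qquad\text{and}\qquad
\ce{(F\circ\rho)(F\circ\rho')}=c_{\rho'\rho^{-1}}\circ\rho .
\]
For a finite set $R\subseteq G_\Pi$ and signs $\varepsilon_\rho$, two applications of the Cauchy--Schwarz inequality give
\[
\Bigl(\sum_{\rho\in R}\varepsilon_\rho\,h\circ\rho\Bigr)^2
\le\ce{\Bigl(\sum_{\rho\in R}\varepsilon_\rho\,F\circ\rho\Bigr)^2}
\le\sum_{\rho,\rho'\in R}|c_{\rho'\rho^{-1}}\circ\rho|
\le D^{1/2}|R|^{3/2}.
\]
There are only countably many choices of $R$ and of the signs, so almost every $\omega$ satisfies all these inequalities. For such $\omega$ and any $\eta>0$, at most $D\eta^{-4}$ rotations $\rho$ have $|h(\rho\omega)|>\eta$. By Lemma~\ref{lem:rec}, the set $\{|h|>\eta\}$ is null.
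\end{proof}

\subsection{Counting with fewer weights}

For a weight $f$ and a non-zero $v\in V$, write $f[v]$ for the function $x\mapsto f(B(x,v))$ on $\Gamma$. Then $f[v]\circ\rho=f[\rho^{-1}v]$, and $\ce{f[v]}=\bar f[v]$ by Lemma~\ref{lem:dense}. We begin with two weights.

\begin{lemma}\label{lem:two}
If $v_1,v_2\in V$ are linearly independent, then $\ce{f_1[v_1]f_2[v_2]}=\bar f_1[v_1]\bar f_2[v_2]$ for all weights $f_1,f_2$.
\end{lemma}

\begin{proof}
If $\spn(v_1,v_2)$ is non-degenerate, then so is its orthogonal complement, which has dimension at least three. The result then follows from Lemma~\ref{lem:dense} and \eqref{eq:fubini}.

In general, by writing $f_1=\bar f_1+(f_1-\bar f_1)$, we may assume that $\bar f_1=0$. Since $k-2>k/2$, there is a non-isotropic vector $a$ orthogonal to $v_1$ and $v_2$. Choose $b$ orthogonal to $v_2$ but not to $v_1$. The plane $\Pi=\spn(a,b)$ is admissible, and $f_2[v_2]$ is invariant under $G_\Pi$.

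The vector $Jv_1$ is a non-zero multiple of $a$, so
\[
B(v_1,\rho_tv_1)=Q(v_1)-\frac{2t^2}{1-\Delta t^2}\,Q(Jv_1)
\]
is a non-constant rational function of $t$. It equals $\pm Q(v_1)$ for only finitely many $t$. For every other rotation $\rho$, the vectors $v_1$ and $\rho^{-1}v_1$ span a non-degenerate plane, so $\ce{f_1[v_1]f_1[\rho^{-1}v_1]}=0$ by the first case. Now apply Lemma~\ref{lem:double} with $F=f_1[v_1]$ and $H=f_2[v_2]$.
\end{proof}

One unweighted direction is enough to reduce any number of weights to two.

\begin{lemma}\label{lem:free}
Let $v_1,\dots,v_m\in V$ be linearly independent. Suppose that some $a\ne0$ is orthogonal to all of them and parallel to none. Then, for all weights $f_1,\dots,f_m$,
\[
\ce{f_1[v_1]\cdots f_m[v_m]}=\bar f_1[v_1]\cdots\bar f_m[v_m].
\]
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. The vectors $b$ for which $B(b,v_i)\ne0$ for exactly one index $i$ span $V$. Hence one of them has $B(a,b)\ne0$. Relabel so that its index is $i=1$.

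The plane $\Pi=\spn(a,b)$ is admissible, and $H=\prod_{i\ge2}f_i[v_i]$ is invariant under $G_\Pi$. The vector $Jv_1$ is a non-zero multiple of $a$, so it is not parallel to $v_1$. By (R2), the vectors $v_1$ and $\rho^{-1}v_1$ are independent for all but at most two rotations $\rho$.

Let $F=(f_1-\bar f_1)[v_1]$. By Lemmas~\ref{lem:two} and~\ref{lem:double}, $\ce{FH}=0$. Therefore $\ce{f_1[v_1]H}=\bar f_1[v_1]\ce H$, and the induction hypothesis applies to $H$.
\end{proof}

\subsection{Doubling two variables}

Let $e_1,\dots,e_k$ be the standard basis, and let $v_1,\dots,v_k$ now denote the dual basis, so that $x_i=B(x,v_i)$.

\begin{definition}
For $i\ne j$, let $W_{ij}$ be the space of vectors in $\spn(e_i,e_j)$ that are orthogonal to $e_l$ for all $l\ne i,j$. The pair $\{i,j\}$ is \emph{good} if $\spn(e_i,e_j)$ is admissible and $W_{ij}$ is either zero or spanned by one non-isotropic vector.
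\end{definition}

\begin{lemma}\label{lem:good}
If $Q$ has a good pair, then the conclusion of Proposition~\ref{prop:main} holds.
\end{lemma}

\begin{proof}
Let the pair be $\{1,2\}$, and put
\[
\Pi=\spn(e_1,e_2),\qquad U=\spn(v_1,v_2),\qquad Z=U+\Pi .
\]
Then $U\cap\Pi=W_{12}$ and $U\cap\Pi^\perp=0$. By (R1), $\rho-1$ maps $U$ onto $\Pi$ whenever $\rho\ne1$. Hence
\begin{equation}\label{eq:span}
U+\rho^{-1}U=Z\qquad\text{for all }\rho\in G_\Pi\setminus\{1\}.
\end{equation}

Let $F=f_1(x_1)f_2(x_2)$ and $H=\prod_{i\ge3}f_i(x_i)$, so that $H$ is invariant under $G_\Pi$. It suffices to show that $\ce{FH}=0$ whenever $\bar f_1=0$ or $\bar f_2=0$. Indeed, this lets us replace general $f_1$ and $f_2$ by $\bar f_1$ and $\bar f_2$, and Lemma~\ref{lem:free}, with $a$ a generic vector of $\Pi$, then evaluates $\ce H$.

So assume that $\bar f_1=0$ or $\bar f_2=0$, and that $|F|\le1$. Put $c_\rho=\ce{F\cdot(F\circ\rho)}$. We verify the hypothesis of Lemma~\ref{lem:double}.

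\emph{Case 1: $W_{12}=0$.} Let $\rho\ne1$. By \eqref{eq:span}, the vectors $v_1,v_2,\rho^{-1}v_1,\rho^{-1}v_2$ form a basis of the four-dimensional space $Z$. None of them is orthogonal to $\Pi$, so a non-zero vector of $Z^\perp$ is parallel to none of them. Lemma~\ref{lem:free} gives $c_\rho=0$.

\emph{Case 2: $W_{12}$ is spanned by a non-isotropic vector $z$.} Now $\dim Z=3$. By \eqref{eq:span}, $L_\rho=U\cap\rho^{-1}U$ is a line for each $\rho\ne1$.

These lines are distinct. To see this, suppose that $s\ne0$ lies in two of them. Then $\rho s-s\in U\cap\Pi=\spn(z)$ for two rotations $\rho\ne1$. By (R2), both $Js$ and $J^2s$ are multiples of $z$. Since $J$ is injective on $U$, it follows that $Jz$ is a non-zero multiple of $z$. This is impossible, because $B(Jz,z)=0$ and $Q(z)\ne0$.

Next we find rotations that fix $U$ and move $Z$. There is a non-isotropic vector $a'\in Z^\perp$. Otherwise $Z^\perp$ would be contained in $Z$ and, having dimension at least two, would meet $U$ non-trivially, contrary to $U\cap\Pi^\perp=0$. Choose $w\in Z\setminus U$ and $b'\in U^\perp$ with $B(w,b')\ne0$, and let $\Pi'=\spn(a',b')$.

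The plane $\Pi'$ is admissible. Every $\gamma\in G_{\Pi'}$ fixes $U$ pointwise, so $F\circ\gamma=F$. The operator $J'$ associated with $\Pi'$ sends $w$ to a non-zero multiple of $a'$, which is not in $Z$. By (R2), the stabilizer of $Z$ in $G_{\Pi'}$ has at most two elements.

Consider distinct $\rho_1,\dots,\rho_r\in G_\Pi\setminus\{1\}$, together with $\gamma_1,\dots,\gamma_r\in G_{\Pi'}$ for which the spaces $Z_j=\gamma_j^{-1}Z$ are distinct. Put
\[
F_j=F\circ\rho_j\circ\gamma_j,\qquad U_j=\gamma_j^{-1}\rho_j^{-1}U\subseteq Z_j .
\]
We claim that $\ce{F_jF_l}=0$ for $j\ne l$. We have $Z_j\cap Z_l=U$ and $U_j\cap U=L_{\rho_j}$. Since the lines $L_\rho$ are distinct, $U_j\cap U_l=0$, and hence $U_j+U_l=Z_j+Z_l$. Thus the four vectors that occur in $F_jF_l$ form a basis of $Z_j+Z_l$. None of them is orthogonal to this space, since $\gamma_j^{-1}\rho_j^{-1}v_i$ is not orthogonal to $\gamma_j^{-1}\Pi$ for $i=1,2$, and likewise for $l$. Lemma~\ref{lem:free} proves the claim.

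By \eqref{eq:equivariant}, $\ce{FF_j}=c_{\rho_j}\circ\gamma_j$. Bessel's inequality for conditional expectations now gives
\begin{equation}\label{eq:bessel}
\sum_{j=1}^rc_{\rho_j}(\gamma_j\omega)^2\le1 .
\end{equation}
For almost every $\omega$, this holds for all of the countably many choices of the $\rho_j$ and $\gamma_j$.

Apply Lemma~\ref{lem:rec} to $\Pi'$ and the sets $\{|c_\rho|>\eta\}$, with $\eta$ rational. For almost every $\omega$ and every $\rho$, there are infinitely many $\gamma\in G_{\Pi'}$ with $|c_\rho(\gamma\omega)|\ge|c_\rho(\omega)|/2$. Given $\omega$ and $\rho_1,\dots,\rho_r$, we can therefore choose such rotations $\gamma_j$ one at a time so that the $Z_j$ are distinct. By \eqref{eq:bessel},
\[
\sum_{\rho\ne1}c_\rho(\omega)^2\le4,
\]
as required.
\end{proof}

Nearly every non-diagonal form has a good pair.

\begin{lemma}\label{lem:exists}
If $Q$ is non-singular, non-diagonal and has no good pair, then, after relabeling the variables, $Q=c_1x_1x_2+c_2x_3x_4+\dots+c_{k/2}x_{k-1}x_k$.
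\end{lemma}

\begin{proof}
Write $m_{ij}=B(e_i,e_j)$. Whenever $\spn(e_i,e_j)$ is admissible, $W_{ij}$ is either this whole plane or an isotropic line.

Suppose first that every $m_{ii}$ is zero. Form a graph by joining $i$ and $j$ when $m_{ij}\ne0$. For each edge $ij$, the space $W_{ij}$ contains $e_i$ or $e_j$, so one end of the edge has degree one. Thus the graph is a union of stars. An isolated vertex, or two leaves with a common neighbor, would make $Q$ singular. So the graph is a perfect matching, as required.

Now suppose that $m_{11}\ne0$. For each $j\ne1$, the space $W_{1j}$ contains a vector $u_j=e_j+t_je_1$. Hence
\[
m_{jl}=-t_jm_{1l}\qquad\text{for }l\ne1,j .
\]
Since $Q$ is not diagonal, $m_{1l}\ne0$ for some $l\ne1$. The symmetry $m_{jl}=m_{lj}$ then gives a constant $\kappa$ with $t_j=\kappa m_{1j}$ for all $j$.

If $m_{1j}=0$ for some $j$, then $e_1\notin W_{1j}$, so $u_j=e_j$ is isotropic. It is then orthogonal to all of $V$, which is impossible. So, after rescaling the basis vectors, we may assume that $m_{1j}=1$ for every $j\ne1$. Again $e_1\notin W_{1j}$, so each $u_j$ is isotropic. Therefore
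\[
m_{jj}=-2\kappa-\kappa^2m_{11}\qquad\text{and}\qquad m_{jl}=-\kappa
\]
for distinct $j,l\ne1$. The vector $e_2-e_3$ is orthogonal to $e_2+e_3$ and to every $e_l$ with $l\ne2,3$. As $Q$ is non-singular, it is not isotropic. Since $e_2\notin W_{23}$, it spans $W_{23}$. Thus $\{2,3\}$ is good, a contradiction.
\end{proof}

\subsection{Finishing the proof}\label{sec:finish}

We now allow $Q$ to be singular. The forms not yet covered will split into three parts, and the circle method handles them directly.

\begin{lemma}\label{lem:split}
Suppose that $Q=Q_1+Q_2+Q_3$, where the $Q_j$ are forms in disjoint sets of variables, $Q_1$ is non-diagonal, and $Q_2$ and $Q_3$ have rank at least two. Then the conclusion of Proposition~\ref{prop:main} holds.
\end{lemma}

\begin{proof}
Products of local functions of the individual coordinates can be absorbed into the weights. After rescaling, it therefore suffices to prove that $\int\prod_if_i(x_i)\,d\mu=0$ when the $f_i$ are internal, are supported on integers of size $O(N)$, and some $\bar f_i$ vanishes. This integral is the standard part of
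\[
N^{2-k}\int_0^1T_1(\alpha)T_2(\alpha)T_3(\alpha)e(-\alpha n)\,d\alpha,
\]
where $T_j$ is the weighted exponential sum of $Q_j$ over its $k_j$ variables, and $k_1+k_2+k_3=k$.

Fix all the variables of $Q_1$ except two that occur together in a cross term $cxy$. Then $T_1$ becomes a bilinear sum $\sum a(x)b(y)e(c\alpha xy)$ with bounded coefficients. By Vinogradov's bilinear estimate, if such a sum has size at least $\delta N^2$, then $\alpha\in\MM(O(\delta^{-O(1)}))$. So there is $\eta>0$ such that $T_1\ll P^{-2\eta}N^{k_1}$ outside $\MM(P)$. By Lemma~\ref{lem:mean},
\[
\int_{\MM(2P)\setminus\MM(P)}|T_1T_2T_3|\ll P^{-\eta}N^{k-2}.
\]
Thus the complement of $\MM(P_0)$ contributes $O(P_0^{-\eta})$ after normalization.

If $P_0$ is standard and $\alpha\in\MM(P_0)$, then $e(\alpha Q(x))$ is a local function on the box. By \eqref{eq:fubini}, $N^{-k}T_1T_2T_3$ is infinitesimal at every such $\alpha$. Since $\MM(P_0)$ has measure $O(N^{-2})$, its contribution is infinitesimal. Let $P_0\to\infty$.
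\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
If $Q$ is non-singular, the result follows from Lemmas~\ref{lem:good}, \ref{lem:exists} and~\ref{lem:split}.

In general, let $e_i'$ be the image of $e_i$ in $V/V^\perp$. Suppose that some basis $\{e_i':i\in I\}$ of this quotient is not orthogonal. The restriction $Q_I$ of $Q$ to the variables in $I$ is then non-singular and non-diagonal, and
\[
Q(x)=Q_I(y),\qquad y=x_I+\Lambda x_{I^c},
\]
for a rational linear map $\Lambda$. For each fixed $x_{I^c}$, apply the non-singular case to $Q_I$ and the appropriate translates of the weights. By Fubini's theorem, we may replace $f_i$ by $\bar f_i$ for each $i\in I$. Lemma~\ref{lem:dense} with $\pi(x)=x_{I^c}$, together with \eqref{eq:fubini}, deals with the other weights.

If there is no such basis, then any two linearly independent $e_i'$ are orthogonal. Grouping parallel $e_i'$ together, we find that $Q=\sum_jc_j\ell_j^2$, where the sum has at least five non-zero terms and the linear forms $\ell_j$ involve disjoint sets of variables. Since $Q$ is non-diagonal, one of the $\ell_j$ involves at least two variables. Lemma~\ref{lem:split} applies with this term as $Q_1$.
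\end{proof}

\section{Solutions in dense sets}\label{sec:app}

The counting lemma reduces Theorem~\ref{thm:roth} to a statement about local solutions. Write $\hat\ZZ=\prod_p\ZZ_p$.

\begin{lemma}\label{lem:local}
Assume Setup~\ref{setup}, with $Q$ indefinite, $Q(\one)=0$ and $n=0$. If $Y\subseteq[0,1]\times\hat\ZZ$ is a Borel set of positive Haar measure, then $\sigma(Y^k)>0$.
\end{lemma}

\begin{proof}
An indefinite form of rank at least five has a non-singular zero over each $\QQ_v$. It follows that every neighborhood of $\one$ has positive $\sigma_v$-measure. Indeed, either $\one$ is itself a non-singular zero, or it lies in $V^\perp$, and then we may add a small non-singular zero to it.

Normalize $\prod_p\sigma_p$ to a probability measure on $\hat\ZZ^k$. By Lemma~\ref{lem:dense}, the law of each coordinate is absolutely continuous. So there is $\eta>0$ such that each coordinate lies in any given set of Haar measure at most $\eta$ with probability at most $1/(2k)$.

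For a finite set $\Sigma$ of places containing $\infty$, put $\QQ_\Sigma=\prod_{v\in\Sigma}\QQ_v$ and $\sigma_\Sigma=\prod_{v\in\Sigma}\sigma_v$. Let $Y_0$ be the set of points of $\QQ_\Sigma^\times$ above which the fiber of $Y$ has measure at least $1-\eta$ in $\prod_{p\notin\Sigma}\ZZ_p$. By the martingale convergence theorem, $Y_0$ has positive measure if $\Sigma$ is large enough. The choice of $\eta$ and the union bound give
\[
\sigma(Y^k)\ge\frac12\,\sigma_\Sigma(Y_0^k)\prod_{p\notin\Sigma}\sigma_p(\ZZ_p^k).
\]

It remains to show that $\sigma_\Sigma(Y_0^k)>0$. Let $m$ be a Haar measure on $\QQ_\Sigma^\times$. By Fubini's theorem,
\[
\int\sigma_\Sigma(t^{-1}Y_0^k)\,dm(t)
=\int m\bigl(\omega_1^{-1}Y_0\cap\dots\cap\omega_k^{-1}Y_0\bigr)\,d\sigma_\Sigma(\omega).
\]
By continuity of translation in $L^1(m)$, the integrand on the right is positive in a neighborhood of $\one$. Hence $\sigma_\Sigma(t^{-1}Y_0^k)>0$ for some $t$. Since $Q$ is homogeneous and $n=0$, dilation by $t$ multiplies $\sigma_\Sigma$ by a positive constant. The result follows.
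\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roth}]
Suppose that the theorem fails for some $\delta$. Taking an ultraproduct, we obtain an internal set $A\subseteq[N]$ of density at least $\delta$ such that the zeros in $A^k$ with distinct coordinates have $\mu$-measure zero. Since $\sigma_\infty$ gives measure zero to hyperplanes, the zeros with a repeated coordinate also have measure zero.

The function $g=\overline{1_A}$ is supported on $[0,1]\times\hat\ZZ$, takes values in $[0,1]$ and has integral at least $\delta$. So $Y=\{g\ge\delta/2\}$ has positive measure. By Proposition~\ref{prop:main} and Lemmas~\ref{lem:HL} and~\ref{lem:local},
\[
\mu(\Gamma\cap A^k)=\int g(\omega_1)\cdots g(\omega_k)\,d\sigma\ge(\delta/2)^k\,\sigma(Y^k)>0,
\]
a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

\subsection{Sharpness}\label{sec:sharp}

Theorems~\ref{thm:roth} and~\ref{thm:count} both fail in rank four. Consider
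\[
Q=2x_1x_2-x_3^2-x_4^2 .
\]
This form is indefinite and has $Q(\one)=0$. Its determinant is not a square, so the number of its zeros in $[N]^4$ has order $N^2$ \cite{HB}.

Let $d(x)$ be the product of the primes $p\equiv3\pmod4$ that divide $x$ to an odd power. If $Q(x)=0$, then $d(x_1)$ divides all four coordinates. So the set $A=\{x:d(x)>D\}$ contains only
\[
O\Bigl(\sum_{d>D}N^2/d^2\Bigr)=O(N^2/D)
\]
zeros in $[N]^4$. For each fixed $D$, however, $A$ has density one, because the sums of two squares have density zero. This contradicts the conclusion of Theorem~\ref{thm:roth}. Taking $f_1=1_{[N]\setminus A}$ and $f_i=1_{[N]}$ for $i\ge2$ contradicts that of Theorem~\ref{thm:count}. The example concerns the number of solutions and says nothing against their existence.

\subsection{Bounds and sparser sets}

It would be interesting to make Theorem~\ref{thm:count} quantitative. The saving in each doubling step is limited by the number of integer points on a typical conic, which is only a power of $\log N$, and we expect it to be too small to give an asymptotic formula in five prime variables. That problem appears to need a further idea.

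\end{document}
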